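\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tM}{\widetilde{\fM}}
\newcommand{\tN}{\widetilde{\fN}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tK}{\widetilde{\cK}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
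\newcommand{\cV}{\mathcal{V}}
\newcommand{\Mac}{\mathsf{M}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Lot}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Wreath Macdonald operators for all finite subgroups]
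{Wreath Macdonald operators for all finite subgroups of $SL_2(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct explicit commuting operators whose joint eigenfunctions are the
wreath Macdonald polynomials of an arbitrary finite subgroup of $SL_2(\C)$.
We also show that the derived McKay correspondence turns Nakajima's Hecke
correspondences into vertex operators, and we prove an inductive formula and a
Macdonald--Koornwinder duality for wreath Procesi bundles.
\end{abstract}

\maketitle

\section{Introduction}

Haiman \cite{H2} proposed a version of Macdonald theory for every finite
subgroup $\Gamma\subset SL_2(\C)$. Its \textit{wreath Macdonald polynomials} are
the characters of the fibers of Procesi bundles on the $\Gamma$-fixed loci in
Hilbert schemes of the plane. These bundles exist for all $\Gamma$
\cite{BK,L1}. They are obtained by quantization in positive characteristic,
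however, and the construction does not compute the characters.

For cyclic $\Gamma$ there is now an explicit theory. Wen \cite{Wen} related the
polynomials to the quantum toroidal algebra. Orr and Shimozono \cite{OS} found
their difference operators, with proofs and higher operators appearing in
\cite{OSW}. Romero and Wen \cite{RW} established Macdonald--Koornwinder duality
and a Tesler identity. All of this rests on the triangularity conditions proved
in \cite{BF}, which come from a two-dimensional torus. A group of type $D$ or
$E$ commutes only with the scalars, so the fixed points are no longer isolated
and these conditions are not available. The first footnote of \cite{OS} sets
such groups aside, and to our knowledge none of the results above has been
extended to them.

In this paper we develop the explicit theory for \textit{every} $\Gamma$. We give
a constant term formula for the first-order operators (Theorem~\ref{T:main}).
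We identify Nakajima's Hecke operators with vertex operators, with no
undetermined scalars (Theorem~\ref{T:hecke}). This produces higher operators,
whose joint eigenfunctions are exactly the wreath Macdonald polynomials
(Theorem~\ref{T:higher}). We also obtain an inductive formula for the Procesi
bundles themselves (Theorem~\ref{T:pieri}), Macdonald--Koornwinder duality as
an isomorphism of sheaves (Theorem~\ref{T:dual}), and an interpolation property
which determines the $K$-theory class of the Procesi bundle from tautological
classes (Theorem~\ref{T:interp}).

Our proofs use the existence of Procesi bundles but make no use of quantum
toroidal algebras. We deform $\C^2/\Gamma$ to a smooth surface, where Haiman's
results apply, and we transport two isomorphisms of sheaves back to the central
fiber by estimating depth. These are the inductive formula and the duality. The
operators are then deduced from them, which reverses the order of the cyclic
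theory.

\section{Macdonald polynomials}

We use plethystic notation, with $\Omega[X]=\sum_{k\ge0}h_k[X]$.

\subsection{The eigenoperator}
Let $H_\mu=\tilde H_\mu[X;q^{-1},t^{-1}]$ be the modified Macdonald polynomial
with inverted parameters. In this normalization the Macdonald operator reads
\begin{align}\label{E:D}
Df=[z^0]\ \Omega[X/z]\,f[X-(1-q)(1-t)z].
\end{align}
Its eigenvalue on $H_\mu$ is $(1-q)(1-t)$ times the bigraded Hilbert series of
the monomial ideal of $\mu$; see \cite{GHT}.

\subsection{Hilbert schemes of surfaces}
Let $S$ be a smooth quasi-projective surface, or a smooth family of such over a
smooth base. Let $S^{[n]}$ be its (relative) Hilbert scheme, and let $\cE^{[n]}$
be the tautological bundle attached to a vector bundle $\cE$ on $S$. Write
$P^S_n$ for the direct image on $S^{[n]}$ of the structure sheaf of
$(S^{[n]}\times_{\Sym^nS}S^n)_{\mathrm{red}}$.

\begin{thm}[{\cite[\S3]{H1}; see also \cite[\S1]{L2}}]\label{T:H}
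\begin{enumerate}
\item The sheaf $P_n^S$ is locally free of rank $n!$. Its
$\fS_{n-1}$-invariants are $\cO^{[n]}$ and its sign component is
$\det\cO^{[n]}$. Multiplication followed by antisymmetrization is a perfect
pairing $P_n^S\otimes P_n^S\to\det\cO^{[n]}$.
\item If $\pi$ and $\rho$ are the projections of the nested Hilbert scheme to
$S^{[n-1]}$ and $S^{[n]}$, then $P_n^S=R\rho_*\pi^*P^S_{n-1}$.
\item The pullback of $P^S_{a+b}$ to the locus of disjoint pairs in
$S^{[a]}\times S^{[b]}$ is induced from $P^S_a\boxtimes P^S_b$.
\end{enumerate}
\end{thm}

Haiman treats $S=\C^2$. The assertions are \'etale local, so they hold in the
stated generality.

\section{Wreath Macdonald polynomials}

Let $\Gamma\ne1$ be a finite subgroup of $SL_2(\C)$. If $\Gamma$ is cyclic, we
take it to be diagonal and let $T$ be the diagonal torus of $GL_2(\C)$. Otherwise
$T$ is the group $\C^\times$ of scalars. Let $A=\C[x,y]$, where $x,y$ have
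$T$-weights $q,t$, so that $t=q$ in the second case. Let $L\subset A$ be the
space of linear forms, and set
\begin{align*}
\K=\mathrm{Frac}\,R(T),\qquad \hbar=qt,\qquad M=1-L+\hbar\in R(T\times\Gamma).
\end{align*}
Over $\K$ the element $M$ is invertible, and its inverse is the character of $A$.

Let $\{N_i\}_{i\in I}$ be the irreducible representations of $\Gamma$, with $N_0$
trivial. For a $\Gamma$-module $U$, or a virtual bundle of $\Gamma$-modules, put
$U_i=\Hom_\Gamma(N_i,U)$ and call $(\rk U_i)\in\Z^I$ the \textit{type} of $U$. The
regular representation has type $\delta=(\dim N_i)$. We write
\begin{align*}
\det U^a=\bigotimes_{i\in I}(\det U_i)^{a_i}\quad(a\in\Z^I),\qquad
\langle U,U'\rangle=\sum_{i\in I}U_i^\vee U_i'.
\end{align*}
The lattice $\Z^I$ has the standard basis $\{\alpha_i\}$, the dot product
$a\cdot b$, and the Cartan form $(a,b)$ of the McKay graph. The Cartan form is
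positive semidefinite with radical $\Z\delta$.

\subsection{Fixed loci}
Let $\fM_v$ be the variety of $\Gamma$-stable ideals $J\subset A$ such that $A/J$
has type $v$. It is a Nakajima quiver variety. It is nonempty if and only if
$n(v)=v_0-\frac12(v,v)\ge0$, and it is then smooth, connected and symplectic of
dimension $2n(v)$ \cite{N1,CB,VV,Wa}.

Each coset of $\Z\delta$ contains exactly one $v$ with $n(v)=0$. We call the
unique point $C$ of this $\fM_v$ a \textit{core}. Once a core is fixed, we write
$\fM_n$ for $\fM_{v+n\delta}$. The intersections of $C$ with the ideals of $n$ free
orbits are dense in $\fM_n$, so every $J\in\fM_n$ is contained in $C$. Let $\cV$ and
$\cQ$ be the vector bundles with fibers $A/J$ and $C/J$, and put
\begin{align*}
W=1-M\cV,\qquad \sJ_i=(M^{-1}W)_i.
\end{align*}
Thus $W$ is the class of $J\Lot_A\C$, and the value of $\sJ_i$ at a $T$-fixed point
$J$ is the character of $J_i$. Let $w$ be the type of $W$. It depends only on the
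core, and
\begin{align}\label{E:w}
w\cdot\beta=\beta_0-(v,\beta),\qquad w\cdot\delta=1,\qquad \det W^\delta=1.
\end{align}
The last equality holds because $L\otimes\cV$ and $\cV\oplus\hbar\cV$ have the same
determinant. We also set
\begin{align*}
\cL=\det\cQ^{\alpha_0-w},\qquad \nabla=(-1)^n\det\cQ_0 .
\end{align*}

\subsection{Procesi bundles}
Let $\Gamma_n=\Gamma^n\rtimes\fS_n$, $B_n=A^{\otimes n}\rtimes\Gamma_n$, $B=B_1$ and
$Y=\C^2/\Gamma$. For generic $\theta\in\Z^I$, let $\fN^\theta_n\to\Sym^nY$ be the
quiver variety with dimension vector $n\delta$, framing $\alpha_0$ and stability
condition $\theta$. Let $\cT$ be its tautological bundle of type $n\delta$. Our sign
convention is that $\det\cT^\theta$ is ample.

\begin{thm}[{\cite{BK}, \cite[Theorem 1.2]{L1}}]\label{T:L}
There is a $\C^\times$-equivariant vector bundle $P_n$ on $\fN_n^\theta$ such that
$\End P_n=B_n$ as graded $\C[\Sym^nY]$-algebras, $\Ext^{>0}(P_n,P_n)=0$,
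$P_n^{\Gamma_n}=\cO$, and $P_n^{\Gamma_{n-1}}\cong\cT$. The functor
$\Phi=R\Gamma(P_n\otimes-)$ is an equivalence from $D^b(\fN_n^\theta)$ to
$D^b(B_n\text{-}\mathrm{mod})$, with inverse $P_n^\vee\Lot_{B_n}-$.
\end{thm}

One has $\fM_n\cong\fN_n^\theta$ for
\begin{align}\label{E:theta}
\theta=a+(a\cdot\delta)(\alpha_0-w),\qquad a\in\Z_{>0}^I\text{ generic},
\end{align}
so we may regard $P_n$ as a bundle on $\fM_n$. The isomorphism is constructed in
Lemma~\ref{L:family}, and Lemma~\ref{L:procesi} shows that $P_n$ is unique and
$T$-equivariant.

\subsection{Definition of wreath Macdonald polynomials}
Let $\La^{\otimes I}$ be the $\K$-algebra of symmetric functions in alphabets
$X^{(i)}$, $i\in I$, and put $X=\sum_iX^{(i)}N_i$. Then $f[U]$ denotes the result
of the substitution $X^{(i)}\mapsto U_i$. Label the irreducible $\Gamma_n$-modules
$V_\la$ by $I$-tuples of partitions in such a way that $s_\la[U]$ is the
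multiplicity space of $V_\la$ in $U^{\otimes n}$. Let
$K_v=K_T(\fM_v)\otimes_{R(T)}\K$; for a fixed core we also write $K_n$.

\begin{dfn}
Let
\begin{align*}
H_n=\sum_\la[\Hom_{\Gamma_n}(P_n,V_\la)]\,s_\la[X]\ \in\ K_n\otimes\La^{\otimes I}.
\end{align*}
The wreath Macdonald polynomial $H_J$ of a $T$-fixed ideal $J\in\fM_n$ is the
restriction of $H_n$ to $J$.
\end{dfn}

So $H_J$ is the Frobenius character of $P_n|_J$ with $q,t$ inverted. For cyclic
$\Gamma$ these are the polynomials of \cite{H2,BF}, up to the choices of
convention described in \cite{OS2}.

Let $\La_v$ be a copy of the degree $n(v)$ part of $\La^{\otimes I}$, and let $\chi$
denote the equivariant Euler characteristic. The \textit{McKay map} is
\begin{align*}
\Psi:K_v\to\La_v,\qquad \Psi(\xi)=\chi(\xi\cdot H_n).
\end{align*}
It sends the skyscraper sheaf at $J$ to $H_J$. By Theorem~\ref{T:L}, the
coefficients of $H_n$ form an $R(T)$-basis of $K_T(\fM_v)$, and their Euler
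pairings with their duals form the identity matrix modulo terms of positive
degree. Hence the form $\chi(\xi\eta)$ on $K_v$ is perfect and $\Psi$ is an
isomorphism.

\section{Wreath Macdonald operators}

\subsection{First-order operators}
Let $F=\bigoplus_iF_i\otimes N_i$ with $F_i=\C^{\delta_i}$, and let
$G=\prod_iGL(F_i)$. We identify $F_i$ with its character
$z_{i,1}+\dots+z_{i,\delta_i}$. Write $\int_G$ for the multiplicity of the trivial
representation, that is, for the constant term against the Weyl measure.

\begin{dfn}
Fix a core. For a virtual character $\phi$ of $G$ and $f\in\La^{\otimes I}$, set
\begin{align}\label{E:op}
\sD(\phi)f=\frac1{1-\hbar}\int_G\phi\cdot\det F^{-w}\cdot
\Omega\big[\langle F,(L-\hbar)F\rangle\big]\,
\Omega\big[\langle F,X\rangle\big]\,f[X-MF].
\end{align}
The wreath Macdonald operators are $\Mac^{(i)}=\sD(F_i)$, for $i\in I$.
\end{dfn}

The first factor $\Omega$ is expanded in powers of $q$ and $t$. The series which
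result are combinations of characters of modules of covariants, so they lie in
$\K$. Since $w\cdot\delta=1$, the operator $\Mac^{(i)}$ preserves degree.

\begin{thm}\label{T:main}
For every $\Gamma$, every core, and all $i$ and $n$, one has
$\Mac^{(i)}H_n=\sJ_iH_n$. Equivalently, $\Mac^{(i)}\Psi(\xi)=\Psi(\sJ_i\xi)$. In
particular, for every $T$-fixed ideal $J$,
\begin{align*}
\Mac^{(i)}\cdot H_J=\ch\Hom_\Gamma(N_i,J)\cdot H_J .
\end{align*}
\end{thm}

\begin{ex}
Let $\Gamma$ be the quaternion group, with $N_0,\dots,N_3$ one-dimensional and
$L=qN_4$. Put $F_a=z_a$ for $0\le a\le3$ and $F_4=u_1+u_2$, and take $C=A$. Then
$\Mac^{(i)}f$ is the constant term of
\begin{align*}
\frac{(1-q^2)^5}{2}\cdot\frac{F_i}{z_0}\cdot
\frac{\prod_{b\ne b'}(1-u_b/u_{b'})(1-q^2u_b/u_{b'})}
{\prod_{a,b}(1-qz_a/u_b)(1-qu_b/z_a)}\cdot
\Omega\big[\langle F,X\rangle\big]\,f[X-MF],
\end{align*}
where $(MF)_a=(1+q^2)z_a-qF_4$ and $(MF)_4=(1+q^2)F_4-q\sum_az_a$. The fixed locus
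in $\fM_1$ consists of a projective line and three points. With
$E=X^{(0)}+(q^{-1}+q^{-3})X^{(4)}$, the corresponding polynomials are
\begin{align*}
E+q^{-2}(X^{(1)}+X^{(2)}+X^{(3)})\qquad\text{and}\qquad
E+q^{-2}(X^{(a)}+X^{(b)})+q^{-4}X^{(c)},
\end{align*}
where $\{a,b,c\}=\{1,2,3\}$. These are four vectors in a space of dimension five.
The operators have a Jordan block here, which does not happen in the cyclic case.
\end{ex}

\subsection{Hecke correspondences and higher operators}
Let $Z_i\subset\fM_v\times\fM_{v+\alpha_i}$ be the variety of pairs $J\supset J'$.
It has projections $\pi$ and $\rho$ to the two factors and carries the line bundle
$\ell=(J/J')_i$. With $w$ the type of $W$ on $\fM_v$, define
\begin{align*}
\se_i^+&:K_{v+\alpha_i}\to K_v,&
\se_i^+\xi&=\pi_*(\ell^{\,1-w_i}\rho^*\xi),\\
\se_i^-&:K_v\to K_{v+\alpha_i},&
\se_i^-\xi&=(-1)^{w_i-1}\det(\hbar^{-1}W_i)\cdot\rho_*(\ell\,\pi^*\xi),\\
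\sE_i^+&:\La_{v+\alpha_i}\to\La_v,&
\sE_i^+f&=[z^0]\ z^{1-w_i}\,\Omega[X^{(i)}/z]\,f[X-zMN_i],\\
\sE_i^-&:\La_v\to\La_{v+\alpha_i},&
\sE_i^-f&=[z^0]\ z^{w_i-1}\,\Omega[-X^{(i)}/\hbar z]\,f[X+zMN_i].
\end{align*}

\begin{thm}\label{T:hecke}
For all $i\in I$, including $i=0$, one has
$\Psi\nabla^{-1}\circ\se_i^\pm=\sE_i^\pm\circ\Psi\nabla^{-1}$.
\end{thm}

For $k\ge1$, let $\sE^+_{i,k}=(\ad\Mac^{(i)})^k\,\sE_i^+$, an operator on
$\bigoplus_v\La_v$. The \textit{higher wreath Macdonald operators} are
\begin{align*}
\Mac_k^{(i)}=(1-\hbar^{-1})\big(\sE^+_{i,k}\sE_i^--\hbar\,\sE_i^-\sE^+_{i,k}\big).
\end{align*}

\begin{thm}\label{T:higher}
One has $\Mac_k^{(i)}\Psi(\xi)=\Psi\big(h_k[(1-\hbar^{-1})W_i]\,\xi\big)$, so the
$\Mac_k^{(i)}$ commute. Their joint eigenfunctions in $\La_v$ are exactly the
scalar multiples of the $H_J$ for $J\in\fM_v^T$.
\end{thm}

The coefficient of $s_{(n)}[X^{(0)}]$ in $H_J$ is $1$, so these operators determine
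$H_J$.

\subsection{Pieri rule, duality and interpolation}
Fix a core. Let $Z\subset\fM_{n-1}\times\fM_n$ be the scheme of pairs $J\supset J'$,
again with projections $\pi$ and $\rho$. The bundle $J/J'$ has type $\delta$, and we
denote it by $F$. In this way representations of $G$ give vector bundles on $Z$.

\begin{thm}\label{T:pieri}
The scheme $Z$ is a local complete intersection of dimension $2n$, and there is an
equivariant isomorphism of sheaves of $B_{n-1}\otimes B$-modules
\begin{align*}
P_n\cong R\rho_*\big(\pi^*P_{n-1}\otimes F\otimes F_0^{-1}\big).
\end{align*}
\end{thm}

On $\fM_n\times\fM_m$ we mark objects from the second factor with a prime. Applying
$\Phi^{-1}$ to the $n$-th tensor power of the universal ideal $\mathcal J'$ gives a
complex
\begin{align*}
\cK_{n,m}=P_n^\vee\Lot_{B_n}(\mathcal J')^{\otimes n},
\qquad\text{whose class is } H_n[W'].
\end{align*}

\begin{thm}\label{T:dual}
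The complex $\cK_{n,m}$ is a torsion-free sheaf, and $\cK_{n,0}\cong\cL$. The
exchange of factors identifies $\cK_{n,m}\otimes\cL^{-1}$ with the corresponding
sheaf on $\fM_m\times\fM_n$. In particular, if $J$ and $J'$ are $T$-fixed ideals
with core $C$, then $H_J[W|_C]$ is the monomial $\cL|_J$, and
\begin{align*}
\frac{H_J[W|_{J'}]}{H_J[W|_C]}=\frac{H_{J'}[W|_J]}{H_{J'}[W|_C]}.
\end{align*}
\end{thm}

\begin{ex}
Let $\Gamma=\{\pm1\}$ and $C=A$, so that $\cL=\cO$. For $J=(x^3,xy,y^2)$ and
$J'=(x^2,y)$ one has $H_{J'}=X^{(0)}+q^{-1}X^{(1)}$ and
\begin{align*}
H_J=(h_2+q^{-2}e_2)[X^{(0)}]+(q^{-1}+t^{-1})X^{(0)}X^{(1)}
+\hbar^{-1}(q^2h_2+e_2)[X^{(1)}].
\end{align*}
Both sides of the duality equal $q^2+qt-q^3t$.
\end{ex}

\begin{thm}\label{T:interp}
For each $\xi\in K_n$ there is a unique $f\in\La^{\otimes I}$ of degree at most $n$
such that $f[W]=0$ in $K_m$ for all $m<n$ and $f[W]=\nabla\xi$ in $K_n$. The
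component of $f$ of degree $n$ is $\Psi(\xi)$.
\end{thm}

\subsection{Recovering the ordinary and cyclic operators}
Formula \eqref{E:op} also makes sense for $\Gamma=1$. Then $G=\C^\times$, $w=1$ and
$\Omega[L-\hbar]=(1-\hbar)/M$, so $\Mac^{(0)}=M^{-1}D$ with $D$ as in \eqref{E:D}.

For cyclic $\Gamma$ the group $G$ is a torus. Up to conventions,
Theorem~\ref{T:main} is then the constant term form of the eigenoperator equation
of \cite{OS,OSW,OS2}. In those papers the difference operators are obtained by
passing to $P$-polynomials in finitely many variables and taking residues. That
passage uses a $\Gamma$-stable line in $\C^2$, which is why we work with the
polynomials $H_J$ in general.

\subsection{Relation to earlier work}
Up to normalization, the $\se_i^\pm$ are among the operators by which the quantum
toroidal algebra acts in \cite{N3,VV}, and the $\sE_i^\pm$ are modes of the vertex
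operators of \cite{Sa,FJW}. For the links between these two settings, see
\cite{Wa,CL}. Theorems~\ref{T:main} and~\ref{T:hecke} together are a counterpart,
for all $\Gamma$, of Wen's theorem \cite{Wen}. That theorem concerns cyclic groups
and holds up to a rescaling of the fixed point basis.

For $\Gamma=1$, Theorem~\ref{T:pieri} is Haiman's Theorem~\ref{T:H}(2), of which Losev
\cite{L2} proved a version by quantization. The numerical duality and the
interpolation property are classical for $\Gamma=1$ (see \cite{GHT,Ok}). Versions
for cyclic groups of order at least three are proved in \cite{RW}.

Several of our techniques are borrowed. Gaining codimension by a deformation is
the method of \cite{L1}. The sheaves $\cK_{n,m}$, and the use of depth to prove
their symmetry, are modeled on Arinkin's Poincar\'e sheaf \cite{Ar}.
Lemma~\ref{L:ct} is an integral formula in the style of \cite{Ne}, proved by
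Teleman's weight argument \cite{Te}. The proof of the Tesler identity by
commutation relations follows the plan of \cite{GHT}.

\section{The proof}

A core $C$ is fixed until \S\ref{SS:hecke}. We will use the following form of the
acyclicity lemma twice.

\begin{lem}\label{L:depth}
Let $\cE$ be a perfect complex on a smooth variety, with cohomology in degrees
$\le0$. For a scheme point $z$ of its support, let $d(z)$ be the largest $k$ such
that the derived fiber of $\cE$ at $z$ has cohomology in degree $-k$. If
$d(z)\le\codim z$ for all $z$, then $\cE$ is a sheaf, and its depth at $z$ is
$\codim z-d(z)$.
\end{lem}

\begin{proof}
Suppose that the lowest cohomology sheaf lies in degree $-k$, and let $z$ be one of
its associated points. The Auslander--Buchsbaum formula for complexes gives
$d(z)=\codim z+k$, so $k=0$. The same formula then gives the depth.
\end{proof}

Recall also that a coherent sheaf which has depth at least two at all points
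outside an open set is the direct image of its restriction to that set.

\subsection{The deformation}
Let $\h$ be the space of central elements of $\C\Gamma$ in which the coefficient of
$1$ vanishes. Let $\tB$ be the $\C[\h]$-algebra whose fiber at $c\in\h$ is
$(\C\langle x,y\rangle\rtimes\Gamma)/([x,y]-c)$. We give $\h^*$ the weight $\hbar$.
All products of families are taken over $\h$, and we put
$\tB_n=\tB^{\otimes n}\rtimes\fS_n$.

We use the following facts from \cite{CBH,EG}. The algebra $\tB$ is flat over
$\C[\h]$ and finite over its center $\C[\tY]$. The map $\tY\to\h$ is a flat family
of irreducible surfaces, with central fiber $Y$ and smooth general fiber. Let
$S\subset\tY$ be the locus where this map is smooth. Over $S$, the algebra $\tB$ is
the endomorphism algebra of a vector bundle $\cR$ of type $\delta$ with
$\cR_0=\cO$. Thus, over $S$, taking $\Gamma$-invariants is an equivalence from
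$\tB$-modules to $\cO_S$-modules.

The core has an equivariant resolution
$0\to A\otimes U'\to A\otimes U\to C\to0$. Lift the first map equivariantly to
$\tB\otimes_\Gamma U'\to\tB\otimes_\Gamma U$. The cokernel $\tC$ of the lift is a
flat deformation of $C$, of projective dimension at most one. Since $C$ annihilates
$\Ext_A^1(C,A)$, the map $\Ext^1_A(C,A)\to\Ext^1_A(C,A/C)$ is bijective. Hence
$\Ext^1_B(C,C)$ is a quotient of $\Hom_B(C,A/C)$, which is the tangent space of the
reduced point $\fM_0$. By the graded Nakayama lemma, $\Ext^1_{\tB}(\tC,\tC)=0$.
Right exactness now gives
\begin{align}\label{E:ext}
\Ext^1_{\tB}(\tC,E)=0\qquad\text{for every quotient $E$ of $\tC$.}
\end{align}
Applied to the simple quotients, this shows that $\tC^\Gamma$ is locally free on
$S$. Its rank is $w\cdot\delta=1$.

Let $\tM_n$ be the Quot scheme, relative to $\h$, of quotients $\cQ$ of $\tC$ of
type $n\delta$. Its central fiber is a closed subscheme of the reduced scheme
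$\fM_n$ containing all its points, so it equals $\fM_n$. The support cycle of
$\cQ_0$ defines a map $\sigma:\tM_n\to\Sym^n\tY$. The Euler form on
finite-dimensional modules over a fiber of $\tB$ is the Cartan form. So the types
of the local summands of a fiber of $\cQ$ are mutually orthogonal. As they add up
to $n\delta$, they are multiples of $\delta$. The support cycle of $\cQ$ is
therefore $|\Gamma|\sigma$, and $\sigma$ is proper. By Grothendieck's embedding,
$\det\cQ^a$ is ample for $a\in\Z^I_{>0}$.

It follows that $\C^\times$ contracts $\tM_n$ into its central fiber. By
semicontinuity we obtain a principle which we will use repeatedly.
\begin{itemize}
\item[$(*)$] No fiber over $\h$ of a closed $\C^\times$-stable subset of $\tM_n$, or
of $\tM_n\times\tM_m$, has larger dimension than the central fiber. If the central
fiber is empty, then so is the subset.
\end{itemize}
Next, consider a cycle $\zeta\in\Sym^nY$ in which $0$ has multiplicity $n_0$ and
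which contains $s$ distinct nonzero points. The fiber $\sigma^{-1}(\zeta)$ is a
product of $s$ punctual Hilbert schemes and an isotropic subvariety of
$\fM_{n_0}$. Hence
\begin{align}\label{E:fiber}
\dim\sigma^{-1}(\zeta)\le n-s.
\end{align}
Let $\tN_n^\theta\to\h$ be the family of quiver varieties with moment map equal to
$c\in\h$.

\begin{lem}\label{L:family}
\begin{enumerate}
\item The scheme $\tM_n$ is smooth over $\h$. Its open subset
$\sigma^{-1}(\Sym^nS)$ is $S^{[n]}$, and the complement has codimension at least two.
\item The complex $R\Hom_{\tB}(\tC,\cQ)$ is a vector bundle of rank $n$. It has
determinant $\det\cQ^w$ and restricts to $\cO^{[n]}$ on $S^{[n]}$.
\item For $\theta$ as in \eqref{E:theta}, there is an isomorphism
$\tM_n\cong\tN_n^\theta$ under which $\cT$ restricts to $\cR^{[n]}$ on $S^{[n]}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Over $S$, quotients of $\tC$ correspond to quotients of the line bundle
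$\tC^\Gamma$. This identifies the open subset with $S^{[n]}$, and $\cQ$ with
$(\cR\otimes\tC^\Gamma)^{[n]}$. The closure of $S^{[n]}$ contains the irreducible
variety $\fM_n$, so $\tM_n$ has dimension at least $2n+\dim\h$ along $\fM_n$. Since
$\fM_n$ is smooth of dimension $2n$, a count of tangent vectors shows that
$\tM_n\to\h$ is smooth there. Now apply $(*)$ to the locus where this map is not
smooth, and to the complement of $S^{[n]}$, which misses the general fiber.

(2) This follows from \eqref{E:ext}, the resolution of $\tC$, and \eqref{E:w}.

(3) The family $\tN_n^\theta$ is smooth, with connected fibers of dimension $2n$
\cite{N1,CB}. A fiber of $\cR^{[n]}$ is generated by the invariant vector $1$, and
the types of its submodules are multiples of $\delta$. Since $\theta\cdot\delta>0$,
it is a stable framed module. This gives an injective map
$S^{[n]}\to\tN_n^\theta$ between smooth varieties of the same dimension, hence an
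open embedding (cf.~\cite{Ku}). It meets every fiber. On a general fiber it is
proper, and therefore surjective. So its complement has codimension at least two.

On $S^{[n]}$ we have $\det\cQ^b=\det\cT^b$ whenever $b\cdot\delta=0$, because the
norm of $\tC^\Gamma$ cancels. Taking $b=a-(a\cdot\delta)w$ and using (2), we get
$\det\cQ^a=\det\cT^\theta$. The linear map $a\mapsto\theta$ is invertible, so
$\theta$ is indeed generic. Both families are smooth and projective over an affine
variety. Hence both are the Proj of the section ring of this line bundle on
$S^{[n]}$.
\end{proof}

\begin{lem}\label{L:procesi}
The bundle $P_n$ extends to a vector bundle $\tP_n$ on $\tM_n$ such that
$R\End\tP_n=\tB_n$ and $\tP_n^\vee\Lot_{\tB_n}\tP_n=\cO_\Delta$ on
$\tM_n\times\tM_n$. Moreover,
\begin{align}\label{E:open}
\tP_n|_{S^{[n]}}=P_n^S\otimes_{\cO_{S^n}}\cR^{\boxtimes n}.
\end{align}
\end{lem}

\begin{proof}
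Since $P_n$ is $\C^\times$-equivariant and has no higher self-extensions, it
extends to an equivariant bundle $\tP_n$ with no higher self-extensions, and
$\tP_n^{\Gamma_n}=\cO$. The algebra $\End\tP_n$ is a graded flat deformation of
$B_n$, and so it is a symplectic reflection algebra \cite[\S\S2.2--2.3]{L1}. Its
parameters are a scalar $k$ and a central element $c'\in\C\Gamma$, both linear in
$c$, and
\begin{align}\label{E:sra}
[x_n,y_n]=c'_n+k\sum_{j<n}\sum_{g\in\Gamma}s_{jn}\,g_n\,g_j^{-1}.
\end{align}
Here subscripts indicate tensor factors and $s_{jn}$ is a transposition. If $k=0$
and $c'=c$, the algebra is $\tB_n$. (For $n=1$ there is no parameter $k$.)

Over the smooth locus of $\Sym^nY$, the bundle $P_n$ is the direct image of
$\cO_{\C^{2n}}$. So there is a canonical $B$-linear isomorphism
$P_n^{\Gamma_{n-1}}\cong\cT$ over this locus. It differs from the isomorphism of
Theorem~\ref{T:L} by an automorphism of $P_n^{\Gamma_{n-1}}$, which extends to
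$\fM_n$ because $\End P_n$ is reflexive over $\Sym^nY$. Thus the canonical
isomorphism extends to $\fM_n$. By rigidity it lifts to a
$\C^\times\times\Gamma$-equivariant isomorphism $\tP_n^{\Gamma_{n-1}}\cong\cT$. The
lift takes $x_n,y_n$ to the tautological endomorphisms $x,y$. Indeed, the
differences have degree one, while the ideal $\h^*\cdot\End\tP_n$ begins in degree
two.

Over $S^{[n]}$ we have $[x,y]=c$ on $\cT$. For $n\ge2$, the double sum in
\eqref{E:sra} acts on $\cT_0$ with the two eigenvalues $(n-1)|\Gamma|$ and
$-|\Gamma|$. Hence $k=0$, and then $c'=c$. The natural map to $\cO_\Delta$ is an
isomorphism on the central fiber by Theorem~\ref{T:L}, and so everywhere by $(*)$.

The center of $\tB_n$ acts on $\tP_n$ through a map $\sigma':\tM_n\to\Sym^n\tY$. At
a general point, the cycle $\sigma'$ contains the support of the fiber of $\cT$,
which consists of the $n$ distinct points of $\sigma$. So $\sigma'=\sigma$. The
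restriction $P'$ of $\tP_n^{\Gamma^n}$ to $S^{[n]}$ is therefore a sheaf on
$S^{[n]}\times_{\Sym^nS}S^n$. Being torsion-free over $S^{[n]}$, it is a module over
$P_n^S$.

The invariant section $1$ gives a map $P_n^S\to P'$. This map is an isomorphism
where the $n$ points are distinct. It is an isomorphism on $\fS_{n-1}$-invariants
everywhere, because $\cT_0=\cO^{[n]}$ is generated over $\cO_S$ by the section of
degree zero. At the generic point of the divisor where two points collide, the
cokernel is induced from the subgroup generated by $s_{n-1,n}$. This subgroup meets
$\fS_{n-1}$ trivially, so a nonzero cokernel would have nonzero
$\fS_{n-1}$-invariants. Our map of vector bundles is thus an isomorphism in
codimension one, hence everywhere. Morita equivalence now gives \eqref{E:open}.
\end{proof}

Isomorphisms of vector bundles extend across codimension two, so \eqref{E:open}
determines $\tP_n$ and makes it $T$-equivariant. In the same way, using
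Theorem~\ref{T:H}(1) and Lemma~\ref{L:family}(2), we find
\begin{align}\label{E:small}
P_1=\cQ\otimes\cQ_0^{-1},\qquad H_n[-1]=(-1)^n\det\cQ^{-w}.
\end{align}
Theorem~\ref{T:H}(3) extends too. So if $J\in\fM_n$, and $C/J=\bigoplus_pC/J^p$ is
the decomposition according to the points $p\in Y$, with $J^p\in\fM_{n_p}$, then
\begin{align}\label{E:factor}
P_n|_J\ \text{ is induced from the $\textstyle\bigotimes_pB_{n_p}$-module }\
\textstyle\bigotimes_pP_{n_p}|_{J^p}.
\end{align}

\subsection{Proof of Theorem~\ref{T:pieri}}\label{SS:pieri}
Let $\tZ\subset\tM_{n-1}\times\tM_n$ be the nested Quot scheme. Its open subset
$\tZ^\circ=\rho^{-1}(S^{[n]})$ is the nested Hilbert scheme of $S$. The scheme $\tZ$
lies in the closed set $\Xi$ of pairs $(J,J')$ such that
$\sigma(J')=\sigma(J)+p$ for some point $p$.

We first estimate dimensions in the central fiber. Suppose that $\sigma(J')$ has $s$
distinct nonzero points, so that it varies in a family of dimension $2s$. If $p$ is
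nonzero and does not occur in $\sigma(J)$, then by \eqref{E:fiber} the pairs form a
set of dimension at most $2s+(n-s)+(n-s)=2n$. Otherwise the bound is $2n-1$. In the
first case a point of $Z$ is determined by $(J,p)$, so the condition
$0\in\sigma(J')$ again cuts the dimension to at most $2n-1$. Since $\tZ^\circ$
contains the general fiber, $(*)$ gives
\begin{align}\label{E:dims}
\dim\Xi_c\le2n\quad(c\in\h),\qquad
\dim(\tZ\setminus\tZ^\circ)\le2n+\dim\h-2.
\end{align}

Next we give equations for $Z$. Let $R=\Hom_\Gamma(L\otimes F,F)$, let $\mathfrak g_0$
be the space of traceless elements of $\End_\Gamma F$, and let
$\mu:R\to\mathfrak g_0$ be the map $[x,y]$. We have $\dim R=2\dim G$, and $\mu$ is
flat \cite[Theorem 1.1]{CB}. On $\fM_{n-1}$, choose an equivariant presentation
\begin{align*}
0\to\cG\to A\otimes U\to\mathcal J\to0
\end{align*}
of the universal ideal, with $U$ a vector bundle. Then $\cG$ is locally projective
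over $\cO\otimes B$. Call a point of $R\times\Hom_\Gamma(U,F)$ \textit{stable} if the
image of $U$ generates $F$ under $x$ and $y$. The scheme $Z$ is the zero locus of a
section of the bundle $\Hom_B(\cG,F)$ on
\begin{align}\label{E:ambient}
\big(\mu^{-1}(0)\times\Hom_\Gamma(U,F)\big)^{\mathrm{stable}}/G.
\end{align}
This space is a local complete intersection of dimension $2n-1+\rk U$, and the
bundle has rank $\rk U-1$. By \eqref{E:dims} the section is regular. The same
description applies locally on $\tM_{n-1}$, with $\mu^{-1}(\h)$ in place of
$\mu^{-1}(0)$. Hence $\tZ$ is a local complete intersection of dimension
$2n+\dim\h$, and it is flat over $\h$.

Now consider the perfect complex
$\cN=\tP_{n-1}^\vee\Lot_{\tB_{n-1}}\tP_n$ on $\tM_{n-1}\times\tM_n$. The action of the
center of $\tB_{n-1}$ shows that $\cN$ is supported on $\Xi$, which has codimension
at least $2n-2$. The fibers of $\tB_{n-1}$ are filtered deformations of $B_{n-1}$,
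so they have global dimension at most $2n-2$. By Lemma~\ref{L:depth}, $\cN$ is a
sheaf of depth at least $\codim z-(2n-2)$ at each point $z$. In particular its
associated points have codimension $2n-2$. By \eqref{E:dims} they lie over the
generic point of $\h$.

Over $S^{[n]}$, Theorem~\ref{T:H}(2) and \eqref{E:open} give
$\tP_n=R\rho_*(\pi^*\tP_{n-1}\otimes F\otimes F_0^{-1})$. Substitute this into the
definition of $\cN$ and use the formula for $\cO_\Delta$ in
Lemma~\ref{L:procesi}. We get
\begin{align}\label{E:kernel}
\cN\cong\cO_{\tZ}\otimes F\otimes F_0^{-1}
\end{align}
on $\tM_{n-1}\times S^{[n]}$. This open set contains the associated points of $\cN$,
so $\cN$ is supported on $\tZ$. By \eqref{E:dims}, both sides of \eqref{E:kernel}
have depth at least two outside the open set. So \eqref{E:kernel} holds everywhere.
We restrict it to the central fiber, tensor with $P_{n-1}$, and push forward to
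$\fM_n$. This gives the theorem. \qed

\subsection{Pieri operators}
Let $K=\bigoplus_nK_n$ and $\widehat K=\prod_nK_n$. For a virtual character $\phi$ of
$G$, define operators on $K$ by
\begin{align*}
\sa(\phi)\xi=\pi_*(\phi\cdot\rho^*\xi),\qquad
\sa^*(\phi)\xi=\rho_*(\phi\cdot\pi^*\xi).
\end{align*}
The map $\pi_*$ is defined after localization, because $Z$ is proper over
$\fM_{n-1}\times Y$ and $Y$ is a cone. The two operators are adjoint for the form
$\chi(\xi\eta)$. On $Z$ we put $\omega=\det F^{-w}$, and we have
\begin{align}\label{E:pull}
\rho^*W=\pi^*W-MF,\qquad\rho^*\sJ_i=\pi^*\sJ_i-F_i,\qquad
\rho^*\cL=F_0\,\omega\,\pi^*\cL .
\end{align}

The relative dualizing sheaf of $\rho$ is $\omega$. Indeed, by \S\ref{SS:pieri} the
canonical bundle of $Z$ is the determinant of
\begin{align*}
\pi^*T^*\fM_{n-1}+\langle F,LF\rangle-\langle F,F\rangle
-\hbar(\langle F,F\rangle-1)+\langle F,\pi^*W\rangle.
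\end{align*}
Let $g=\dim G$. The first two terms carry symplectic forms of weight $\hbar$. By
\eqref{E:w}, the five terms thus contribute $\hbar^{n-1}$, $\hbar^g$, $1$,
$\hbar^{1-g}$ and $\omega$. The canonical bundle of $\fM_n$ is $\hbar^n$, and the
claim follows.

Let $y_i=p_1[(M^{-1}X)_i]$, so that $y_i[W]=\sJ_i$, and let
$\partial=\partial/\partial p_1[X^{(0)}]$. Then
\begin{align}\label{E:pieri}
\sa(F_i/F_0)H_n=y_iH_{n-1},\qquad \partial H_n=\sa^*(\omega)H_{n-1}.
\end{align}
For the first formula, Theorem~\ref{T:pieri} and the projection formula show that
$\Phi$ takes the functor $R\pi_*(F\otimes F_0^{-1}\otimes\rho^*-)$ to restriction
from $B_n$ to $B_{n-1}\otimes B$. Apply this to $(A\otimes U)^{\otimes n}$, where $U$
is any $\Gamma$-module with a commuting action of an auxiliary torus. The image of
this module under $\Phi^{-1}$ has class $H_n[U]$, and $(A\otimes U)_i$ has character
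$y_i[U]$. For the second formula, apply Grothendieck duality to
Theorem~\ref{T:pieri} and take invariants under the last factor $\Gamma$.

\subsection{A constant term formula}
Define $\ev:\La^{\otimes I}\to\widehat K$ by $\ev(f)=f[W]$.

\begin{lem}\label{L:ct}
\begin{enumerate}
\item If $\phi$ is a polynomial representation of $G$, homogeneous of positive
degree, then $\ev\circ\,\sD(\phi)=\sa(\phi\,\omega)\circ\ev$.
\item One has $R\pi_*(F\otimes\omega)\cong\cO_{\fM_{n-1}}\otimes C$ as equivariant
sheaves of $B$-modules.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fB$ be a smooth affine variety mapping to $\fM_{n-1}^T$. Over $\fB$, the graded
projective module $\cG$ has the form $A\otimes U'$, and $U-U'=W$. Let $u$ and $u'$
be the types of $U$ and $U'$, and let $E=R\times\Hom_\Gamma(U,F)$, a vector bundle
over $\fB$. The space \eqref{E:ambient} is flat over $\fM_{n-1}$. Using the Koszul
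complexes of the section and of $\mu$, we can therefore compute the derived pullback
of $R\pi_*(\phi\otimes\omega)$ to $\fB$ from the $G$-invariant cohomology, on the
stable locus of $E$, of the bundles
\begin{align*}
\cE=\phi\otimes\omega\otimes{\textstyle\bigwedge^a}(\hbar\,\mathfrak g_0^*)
\otimes{\textstyle\bigwedge^b}\Hom_\Gamma(F,U').
\end{align*}
We claim that the stable locus may be replaced by all of $E$.

For a point of $E$, let $F'\subset F$ be the submodule generated by the image of
$U$. Stratify the unstable locus by the type $\beta\ne0$ of $F/F'$. It suffices to
show that the local cohomology of $\cE$ along each stratum has no $G$-invariants.
Write $F=F'\oplus F''$, and let $\C^\times\subset G$ act with weight $0$ on $F'$ and
weight $1$ on $F''$. The stratum is $G\times_{G'}E'$, where $G'$ is the stabilizer of
$F'$ and $E'$ is the set of points at which the generated submodule is $F'$. It is
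smooth. Let $\nu$ be its normal bundle.

The invariant local cohomology is filtered by subquotients of the
$G'$-equivariant cohomology of $\cE\otimes\det\nu\otimes\Sym\nu$ on $E'$. The
variety $E'$ is a vector bundle over its $\C^\times$-fixed locus. The functions on
its fibers have nonnegative weights, as do the functions on the unipotent radical
of $G'$. So this cohomology vanishes if all weights of
$\cE\otimes\det\nu\otimes\Sym\nu$ along the fixed locus are positive. Now
\begin{align*}
\nu=\Hom_\Gamma(U\oplus L\otimes F',F'')\big/\Hom_\Gamma(F',F'')
\end{align*}
has pure weight $1$. Put $r=\dim\Hom_\Gamma(F',F'')$. Then
$\Hom_\Gamma(L\otimes F',F'')$ has dimension
$2r-(\delta-\beta,\beta)=2r+(\beta,\beta)$, so $\det\nu$ has weight
$u\cdot\beta+r+(\beta,\beta)$. The two exterior powers have weights at least $-r$
and $-u'\cdot\beta$, and $\omega$ has weight $-w\cdot\beta$. These four numbers add
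up to $(\beta,\beta)$, which is positive unless $\beta=\delta$. The weights of
$\phi$ are nonnegative, and they are positive if $\beta=\delta$. This proves the
claim.

The alternating sum of the invariant sections of the bundles $\cE$ on $E$ is
$(\sD(\phi)1)[W]$. Take for $\fB$ a Jouanolou torsor over $\fM_{n-1}^T$. By the
localization theorem, $\pi_*(\phi\,\omega)=(\sD(\phi)1)[W]$ in $K_{n-1}$. Part (1)
follows from this and \eqref{E:pull}, because $f[X-MF]$ is polynomial in $F$.

For (2), let $C'=(\C[\mu^{-1}(0)]\otimes F\otimes\omega)^G$. There is a natural map
$\cO\otimes C'\to R\pi_*(F\otimes\omega)$. The scalars in $G$ act trivially on $R$ and
on $F\otimes\omega$, and with weight $-1$ on $\Hom_\Gamma(F,U)$ and
$\Hom_\Gamma(F,U')$. So the claim shows that this map is an isomorphism on the
derived fiber at every $T$-fixed point. For $n=1$ we obtain $C'=\Phi(\cL)$ from
\eqref{E:small}. On the other hand, the dual of $\Phi^{-1}(C)$ is
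$R\Hom_B(C,P_1)=\cL^{-1}$, by Lemma~\ref{L:family}(2). Hence $C'\cong C$. For general
$n$, the cone of the map is an equivariant coherent complex on $\fM_{n-1}\times Y$
whose support contains no $T$-fixed point. It is therefore zero.
\end{proof}

\subsection{Proof of Theorem~\ref{T:dual}}
We begin with $m=0$. By Theorem~\ref{T:pieri}, \eqref{E:pull} and
Lemma~\ref{L:ct}(2),
\begin{align*}
R\Gamma(\fM_n,P_n\otimes\cL)
=R\Gamma\big(Z,\pi^*(P_{n-1}\otimes\cL)\otimes F\otimes\omega\big)
=R\Gamma(\fM_{n-1},P_{n-1}\otimes\cL)\otimes C.
\end{align*}
By induction, $\Phi(\cL)\cong C^{\otimes n}$ as graded $B^{\otimes n}$-modules. The
graded automorphisms of this ideal are scalars, so $\fS_n$ acts by permutations,
possibly twisted by the sign character. Over $\fM_n\cap S^{[n]}$ the bundle $\cL$ is
trivial. A twist would identify it there with $(\det\cO^{[n]})^{-1}$, which for
$n\ge2$ is nontrivial on the fibers of $\sigma$. So there is no twist, and
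$\cK_{n,0}\cong\cL$.

Next we bound the derived fiber of $\cK_{n,m}$ at a closed point $(J,J')$. By
\eqref{E:factor} it is the tensor product over $p\in Y$ of the complexes
\begin{align*}
(P_{n_p}|_{J^p})^\vee\Lot_{B_{n_p}}(J')^{\otimes n_p}.
\end{align*}
Since $J'$ has projective dimension at most one, this factor lies in degrees
$[-n_p,0]$. If $p$ does not occur in $\sigma(J')$, then $J'=C$ near $p$, and the
factor lies in degree $0$ by the case $m=0$. Hence, in the notation of
Lemma~\ref{L:depth},
\begin{align*}
d(J,J')\le\sum_{p\in\sigma(J')}n_p .
\end{align*}
Suppose that this sum equals $k\ge1$ and that $s$ nonzero points $p$ contribute to
it. For fixed $J'$, \eqref{E:fiber} shows that such $J$ form a set of dimension at
most $2n-k-s$. If $s=0$, then $0\in\sigma(J')$, which is a proper closed condition
on $J'$. Thus for each $k\ge1$ the locus $\{d\ge k\}$ has codimension at least $k+1$
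in $\fM_n\times\fM_m$.

Define $\tK_{n,m}$ on $\tM_n\times\tM_m$ by the same formula as $\cK_{n,m}$, using
the universal submodule of $\tC$. By $(*)$, the bound on codimension holds in every
fiber over $\h$, and $\tK_{n,0}$ is a line bundle. By Lemma~\ref{L:depth},
$\cK_{n,m}$ and $\tK_{n,m}$ are torsion-free sheaves. A point $z$ outside
$S^{[n]}\times S^{[m]}$ lies over a proper closed subset of $\h$, so
$\codim z\ge d(z)+2$ if $d(z)\ge1$. The same inequality holds if $d(z)=0$, by
Lemma~\ref{L:family}(1). So $\tK_{n,m}$ has depth at least two at $z$. It is
therefore enough to show that $\tK_{n,m}\otimes\tK_{n,0}^{-1}$ is symmetric on
$S^{[n]}\times S^{[m]}$, and then to restrict to the central fiber.

The natural map $\tK_{n,m}\to\tK_{n,0}$ is generically an isomorphism, so it is
injective. It identifies $\tK_{n,m}\otimes\tK_{n,0}^{-1}$ with an ideal sheaf. Let
$\mathcal I$ and $\mathcal I'$ be the universal ideals of $S^{[n]}$ and $S^{[m]}$.
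Working locally, we may assume that $S$ is affine and that $\tC^\Gamma$ is trivial.
By \eqref{E:open}, our ideal is generated by the values of sections of
$(P_n^S)^\vee$ on the products $f_1\otimes\dots\otimes f_n$ with
$f_j\in\mathcal I'$. By the perfect pairing of Theorem~\ref{T:H}(1), it is generated
by the elements $f_1\wedge\dots\wedge f_n$ of $\det\cO^{[n]}$ with
$f_j\in\mathcal I'$. These are the maximal minors of $\mathcal I'\to\cO^{[n]}$. So our
ideal is the zeroth Fitting ideal of the direct image of
$\cO/(\mathcal I+\mathcal I')$ on $S^{[n]}\times S^{[m]}$. This description is
symmetric in the two factors. \qed

\subsection{Proof of Theorem~\ref{T:main}}

\begin{lem}\label{L:inj}
The map $\ev$ is injective.
\end{lem}

\begin{proof}
Since $M$ is invertible, we must show that $f=0$ if $f[\cV]=0$ in every $K_m$. The
groups $K_T(\fM_m)$ are free, so after rescaling $f$ we may specialize to $t=q$. Then
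$f$ vanishes at the graded character of $A/J$ for every homogeneous ideal $J$ with
core $C$. Let $d\ge1$ bound the degree of $f$.

Suppose we are given homogeneous $\Gamma$-stable ideals $J^0,\dots,J^s$ of finite
codimension, and integers $e_0,\dots,e_s\in[0,d]$ with $e_s=0$. Choose a regular
sequence $u,u'$ of homogeneous invariants of the same degree $r$ which lie in every
$J^b$. Put
\begin{align*}
g_b=u^{(d+1)b}\,(u')^{(d+1)(s-b)+e_b},\qquad J=\sum_bg_bJ^b .
\end{align*}
The $g_b$ minimally generate an ideal of finite codimension in $\C[u,u']$. As a
module, $A$ is the tensor product of $\C[u,u']$ with a multiple of the regular
representation. Hence
\begin{align*}
\ch A/J=\ch A/(g_0,\dots,g_s)+q^{r(d+1)s}\sum_bq^{re_b}\ch A/J^b,
\end{align*}
and the type of the first term is a multiple of $\delta$.

For each $i\in I$, choose two nested homogeneous ideals whose quotient is a copy of
$N_i$. For each $i$ and each $e\in[1,d]$, reserve $d$ pairs of indices $b,b'$ with
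$e_b=e$ and $e_{b'}=0$. Assign the two chosen ideals to each pair, in either order.
Finally, let $J^s$ be the core for which $J$ has core $C$. Varying the orders, we
obtain the characters
\begin{align*}
V+\sum_{i\in I}\sum_{e=1}^dm_{ie}\,q^{a_i}(q^{re}-1)N_i,
\qquad m_{ie}\in\{0,\dots,d\},
\end{align*}
for a fixed character $V$ and fixed integers $a_i$. The matrix
$(q^{kre}-1)_{1\le k,e\le d}$ is invertible, by Vandermonde's formula. So the
$m_{ie}$ are affine coordinates on the space of the variables $p_k[X^{(i)}]$ with
$k\le d$. In these coordinates $f$ has degree at most $d$ and vanishes on a grid of
side $d+1$. Thus $f=0$.
\end{proof}

Theorem~\ref{T:dual} gives $\cL'H_n[W']=\cL H'_m[W]$ in $K_n\otimes K_m$. Let the
operators $\sa$ act on the second factor. We use, in order, Lemma~\ref{L:ct}(1),
duality together with \eqref{E:pull}, the Pieri rule \eqref{E:pieri}, and duality
once more:
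\begin{align*}
(\Mac^{(i)}H_n)[W']&=\sa(F_i\,\omega)\,H_n[W']
=\cL(\cL')^{-1}\,\sa(F_i/F_0)\,H'_{m+1}[W]\\
&=\cL(\cL')^{-1}\,\sJ_i\,H'_m[W]=\sJ_i\,H_n[W'].
\end{align*}
This holds for all $m$, so $\Mac^{(i)}H_n=\sJ_iH_n$ by Lemma~\ref{L:inj}. \qed

\subsection{The Tesler identity}

\begin{lem}\label{L:gen}
For $n\ge1$, the space $K_n$ is spanned by the images of $K_{n-1}$ under
$\sa^*(F_0)$ and the operators $\sa^*(F_i/F_0)$, $i\in I$.
\end{lem}

\begin{proof}
The rank of a matrix can only drop under specialization, so it suffices to prove
this in nonequivariant $K$-theory with rational coefficients. The operators extend
to the family, since $\tZ$ is flat over $\h$. By Lemma~\ref{L:procesi},
$K(\tM_n)=K(\tB_n)=R(\Gamma_n)$, and restriction to $\fM_n$ is an isomorphism. So we
may work in $K(\tM_n)_\Q$.

Let $\Sigma$ be a general fiber of $S\to\h$. Its rational cohomology has a basis
consisting of $1$ and the classes $c_1(\cR_i)$ with $i\ne0$ \cite{KN}. The space
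$\bigoplus_nH^*(\Sigma^{[n]})$ is freely generated by Nakajima's creation operators
$\mathfrak q_k(\gamma)$, for $k\ge1$ and $\gamma\in H^*(\Sigma)$ \cite{N2}. In
particular $H^*(\Sigma^{[n]})$ has the same dimension as $K(\tM_n)_\Q$. Let
$\mathfrak q'=[c_1(\cO^{[n]}),\mathfrak q_1(1)]$. Lehn \cite[Theorem 3.10]{Le} proved
that $[\mathfrak q',\mathfrak q_k(\gamma)]$ is a nonzero multiple of
$\mathfrak q_{k+1}(\gamma)$. He works on a projective surface, but the algebraic
classes $\gamma$ extend to a smooth compactification of $\Sigma$, and these
operators commute with restriction to $\Sigma$.

The operator $\mathfrak q'$ is given on the nested Hilbert scheme by a class which
differs from $c_1(F_0)$ by a class from $\Sigma$. It follows that
$H^*(\Sigma^{[n]})$ is spanned by the classes $\rho_*(\gamma\cdot\pi^*\eta)$, where
$\gamma$ is $1$, $c_1(F_i/F_0)$ or $c_1(F_0)$. These $\gamma$ are the leading terms of
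the Chern characters of $1$, $F_i/F_0-\delta_i$ and $F_0-1$. Assume inductively that
the Chern character maps $K(\tM_{n-1})_\Q$ onto $H^*(\Sigma^{[n-1]})$. By
Grothendieck--Riemann--Roch, it then maps the span in question onto
$H^*(\Sigma^{[n]})$. Comparing dimensions completes the proof.
\end{proof}

For the rest of this subsection we identify $K$ with $\La^{\otimes I}$ by $\Psi$. Let
$\tau f=f[X-1]$, where $1=N_0$, and let $\tau^*:\widehat K\to\widehat K$ be the
adjoint of $\tau$ for the form $\chi(\xi\eta)$. Put $\Theta=(-1)^n\det\cQ^w$, so that
$\nabla=\cL\,\Theta$.

\begin{prop}\label{P:tesler}
One has $\ev\circ\,\Psi\nabla^{-1}=(\Theta\tau^*\Theta^{-1})\circ\tau$.
\end{prop}

\begin{proof}
Theorem~\ref{T:main} and \eqref{E:pieri} say that
\begin{align*}
\sJ_i=\sD(F_i),\qquad y_i=\sa^*(F_i/F_0),\qquad\partial=\sa(\omega).
\end{align*}
We compute two commutators, once from \eqref{E:pull} and once from \eqref{E:op}:
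\begin{align*}
[y_i,\sJ_0]=\sa^*(F_i)=\sD(F_0F_i),\qquad
[\partial,\sJ_i]=-\sa(F_i\,\omega)=\sD(F_i/F_0).
\end{align*}
Formula \eqref{E:op} also gives
$\tau\,\sD(\phi)\,\tau^{-1}=\sD(\phi-\phi/F_0)$. Since
$\nabla y_i=-\sa^*(F_i)\nabla$, we obtain
\begin{align}\label{E:comm}
\tau\nabla y_i=\big(\sJ_i-\sa^*(F_i)\big)\tau\nabla,\qquad
\tau\nabla\sJ_i=\big(\sJ_i+\sa(F_i\,\omega)\big)\tau\nabla .
\end{align}
Consider the two bilinear forms on $K$
\begin{align*}
b_1(\xi,\eta)=\chi\big(\cL\cdot\ev(\Psi\xi)\cdot\eta\big),\qquad
b_2(\xi,\eta)=\chi\big(\Theta^{-1}\cdot\tau\nabla\xi\cdot\tau\nabla\eta\big),
\end{align*}
where the products are taken in $K$-theory. Both forms are symmetric, the first by
Theorem~\ref{T:dual}. Both satisfy $b(y_i\xi,\eta)=b(\xi,\sJ_i\eta)$. For $b_1$ this
is clear. For $b_2$ it follows from \eqref{E:comm} and the relation
$\Theta^{-1}\sa^*(F_i)=-\sa^*(F_i\,\omega)\Theta^{-1}$. For $1\in K_0$, formula
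\eqref{E:small} gives
\begin{align*}
b_2(1,\eta)=\Psi(\nabla\eta)[-1]=\chi(\nabla\Theta^{-1}\eta)=b_1(1,\eta).
\end{align*}
So the radical of $b_1-b_2$ contains $K_0$ and is stable under all $y_i$ and $\sJ_i$.
It is then stable under $\sa^*(F_0)=[y_0,\sJ_0]$, and it equals $K$ by
Lemma~\ref{L:gen}. The equality $b_1=b_2$ says that
$\cL\ev\Psi=\nabla\tau^*\Theta^{-1}\tau\nabla$, as required.
\end{proof}

Put $\mathsf u=\Theta\tau^*\Theta^{-1}$. The operator $\mathsf u-1$ strictly raises
the degree $n$, and $\tau-1$ strictly lowers it.

\begin{proof}[Proof of Theorem~\ref{T:interp}]
By Proposition~\ref{P:tesler}, $\ev$ induces a bijection from the functions of
degree at most $n$ to $K_0\oplus\dots\oplus K_n$. The function
$f=\Psi\nabla^{-1}\tau^{-1}\nabla\xi$ has top component $\Psi(\xi)$ and satisfies
$\ev(f)=\mathsf u\nabla\xi$, so it has the required values.
\end{proof}

\subsection{Proofs of Theorems~\ref{T:hecke} and~\ref{T:higher}}\label{SS:hecke}
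Define series of operators on $\La^{\otimes I}$ by
\begin{align*}
V^+(z)f=\Omega[X^{(i)}/z]\,f[X-zMN_i],\qquad
V^-(z)f=\Omega[-X^{(i)}/\hbar z]\,f[X+zMN_i],
\end{align*}
and let $V^\pm_d=[z^0]\,z^dV^\pm(z)$, which has degree $d$. For $k\ge0$ put
$\se^+_{i,k}\xi=\pi_*(\ell^{\,k+1-w_i}\rho^*\xi)$. On $Z_i$ we have
$\rho^*W=\pi^*W-\ell MN_i$, so $\se^+_{i,k}=(\ad\sJ_i)^k\se_i^+$. We claim that
\begin{align}\label{E:ev}
\se^+_{i,k}\circ\ev=\ev\circ\,V^+_{k+1-w_i},\qquad
\se_i^-\circ\ev=\ev\circ\,V^-_{w_i-1}.
\end{align}

Let $U$ be the kernel of the surjection $L\otimes\cV\oplus\cO\to\cV$. The Koszul
complex shows that $\mathcal J\Lot_A\C$ is represented by a map $\hbar\cV\to U$. Its
fiberwise cokernel is $J/LJ$, and its fiberwise kernel is $\hbar$ times the socle of
$A/J$. The McKay graph has no loops, so $L$ annihilates every module of type
$\alpha_i$. Hence $Z_i$ has two descriptions as a zero locus:
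\begin{itemize}
\item over $\fM_v$, it consists of the rank one quotients $\ell$ of $U_i$ to which
$\hbar\cV_i$ maps by zero;
\item over $\fM_{v+\alpha_i}$, it consists of the lines $\hbar\ell\subset\hbar\cV_i$
which map to zero in $U_i$.
\end{itemize}
By \cite[Theorem 5.7]{N1}, $Z_i$ is Lagrangian. Since
$n(v+\alpha_i)-n(v)=w_i-1$, it has the expected dimension in both descriptions, so
both sections are regular.

For a bundle $\cE$ of rank $r$, the $d$-th power of the universal quotient line
pushes forward to $h_d[\cE]$ if $d>-r$. The $d$-th power of the universal subline
pushes forward to $(-1)^{r-1}\det\cE\cdot h_{d-r}[\cE]$ if $d>0$. Applying these
formulas to the two Koszul resolutions of $\cO_{Z_i}$ gives
\begin{align*}
\pi_*(\ell^d)&=h_d[W_i]&&(d\ge1-w_i),\\
(-1)^{w_i-1}\det(\hbar^{-1}W_i)\,\rho_*(\ell^d)
&=h_{d+w_i-2}[-W_i/\hbar]&&(d\ge1).
\end{align*}
Since $f[W\mp\ell MN_i]$ is a polynomial in $\ell$, this proves \eqref{E:ev}.

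\begin{proof}[Proof of Theorem~\ref{T:hecke}]
Let $\se=\se_i^\pm$ and $\se'=\nabla\Psi^{-1}\sE_i^\pm\Psi\nabla^{-1}$. Both map the
space $K$ of one core to that of another, and both shift the degree $n$ by
$d=\pm(1-w_i)$. By \eqref{E:ev} and Proposition~\ref{P:tesler}, we have
$\se\,\mathsf u\,\tau=\mathsf u\,\tau\,\se'$, that is,
\begin{align*}
\mathsf u^{-1}\se\,\mathsf u=\tau\,\se'\tau^{-1}.
\end{align*}
The left side is $\se$ plus terms of degree greater than $d$. The right side is
$\se'$ plus terms of degree less than $d$. Hence $\se=\se'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:higher}]
We have $(MN_i)_i=1+\hbar$. Therefore $V^+(z)V^-(u)f$ and
$\hbar u^2z^{-2}V^-(u)V^+(z)f$ are the expansions, in $z/u$ and in $u/z$
respectively, of
\begin{align*}
\frac{\Omega\big[X^{(i)}(1/z-1/\hbar u)\big]\,f[X+(u-z)MN_i]}{(1-z/u)(1-z/\hbar u)}.
\end{align*}
Their difference is a sum of two delta functions. At $z=u$ the numerator is
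$\Omega[(1-\hbar^{-1})X^{(i)}/z]\,f$. At $z=\hbar u$ it is a polynomial in $u$. So
for $a+b=k\ge1$ only the first pole contributes to the coefficient of
$z^{-a}u^{-b}$, and
\begin{align*}
(1-\hbar^{-1})\big(V^+_aV^-_b-\hbar\,V^-_{b+2}V^+_{a-2}\big)
=h_k[(1-\hbar^{-1})X^{(i)}].
\end{align*}
Take $a=k+1-w_i$ and $b=w_i-1$, and note that replacing $v$ by $v-\alpha_i$
increases $w_i$ by $2$. By Theorem~\ref{T:interp}, $\ev$ maps onto each $K_v$. So
\eqref{E:ev} shows that
$(1-\hbar^{-1})(\se^+_{i,k}\se_i^--\hbar\,\se_i^-\se^+_{i,k})$ is multiplication by
$h_k[(1-\hbar^{-1})W_i]$. Since $\nabla$ commutes with multiplication operators,
Theorems~\ref{T:main} and~\ref{T:hecke} give the first assertion.

The surjectivity of $\ev$ also shows that the classes $h_k[(1-\hbar^{-1})W_i]$
generate the algebra $K_v$. The joint eigenlines are therefore its one-dimensional
ideals. By the localization theorem, $K_v$ is a product of finite-dimensional local
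algebras with residue field $\K$, one for each connected component of $\fM_v^T$.
Since the form $\chi(\xi\eta)$ is perfect, each factor contains exactly one
one-dimensional ideal, namely the orthogonal complement of its maximal ideal. The
skyscraper sheaf at any point $J$ of the component spans such an ideal, and $\Psi$
sends it to $H_J$.
\end{proof}

\end{document}
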